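\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}

\title[Polynomial congruences and rational points]{Polynomial congruences and rational points in many variables: sharp bounds in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using congruences modulo prime powers, we show that a projective variety of dimension $m$ over a global field has $O(B^{m+1+\epsilon})$ rational points of height at most $B$ with respect to \emph{any} ample line bundle. We also show that a variety cut out by quadrics has $O(B^{(m+1)/2+\epsilon})$ such points outside its lines. Both exponents are best possible, and both bounds are predicted by the Batyrev--Manin conjecture. They follow from an extension to all dimensions of the estimates of Bombieri--Pila and Heath-Brown for curves.
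\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective variety of dimension $m$ over a global field $K$; the reader may take $K=\QQ$. Let $H$ be the usual height on $\PP^N(K)$, so that for $K=\QQ$ we have $H(x)=\max|x_i|$ when the $x_i$ are coprime integers. If $L$ is an ample line bundle on $X$ and $L^{\otimes a}$ embeds $X$ in $\PP^N$, put $H_L=H^{1/a}$. This paper is about upper bounds for
$$
\cN(U,L;B)\ =\ \#\{x\in U(K):\ H_L(x)\le B\},\qquad U\subset X .
$$
When $X$ is given inside $\PP^N$ and $L={\mathcal O}(1)$ we write $\cN(U;B)$.

Questions of this kind lie behind the study of exponential sums and congruences modulo $p^s$. Igusa \cite{I} made his conjecture on these sums with Diophantine equations in view. Wright \cite{W} obtained sharp local estimates for all quasi-homogeneous polynomials in two variables, with no nondegeneracy assumption; see \cite{CMN} for later progress. The circle method converts local estimates into global ones only when there are many variables and few singularities \cite{Bi}. We will make neither assumption.

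The conjecture of Batyrev and Manin \cite{BM} has two consequences which apply to every variety over a number field. By Mori's theory, the exponent it predicts for a subvariety $Y$ is at most $\dim Y+1$. It is at most $(\dim Y+1)/2$ unless $Y$ is covered by curves of degree one. Our first result is that the first consequence holds unconditionally.

\begin{theorem}\label{main-ample}
Let $X$ be a projective variety of dimension $m$ over a global field and let $L$ be an ample line bundle on $X$. For every $\epsilon>0$ there is a constant $C$ such that
$$
\cN(X,L;B)\ \le\ C\,B^{m+1+\epsilon}\qquad(B\ge1).
$$
\end{theorem}

Projective space has the order of $B^{m+1}$ points, so no polarised variety has a larger exponent. For very ample $L$ the theorem is trivial, by linear projection. For general $L$, projection gives only the exponent $a(m+1)$. The case of curves follows from the work of Heath-Brown \cite{HB} and its extensions to global fields (see \cite{PS}). General bounds based on the repulsion between pairs of points were given by McKinnon \cite{Mc} and Tanimoto \cite{T}. We know of no earlier proof of Theorem \ref{main-ample}.

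We prove the second consequence for every system of quadratic equations. For equations of any fixed degree we obtain a saving proportional to the dimension. Lines here are taken over the algebraic closure. If $x$ is a point of an algebraic set $V\subset{\mathbb C}^N$, let $\ell(x)$ be the dimension of the cone $\{h:\ x+{\mathbb C}h\subset V\}$.

\begin{theorem}\label{main-lines}
Let $D\ge2$ and $\epsilon>0$.

{\rm (i)} Let $X\subset\PP^N$ have dimension $m$ and be the zero set of any number of forms of degree at most $D$. If $U$ is the complement of the lines in $X$, then
$$
\cN(U;B)\ \le\ C\,B^{(m+1)(1-1/D)+\epsilon}.
$$

{\rm (ii)} Let $V\subset{\mathbb C}^N$ have dimension $m$ and be the zero set of any number of polynomials of degree at most $D$. For every integer $0\le\ell\le m$,
$$
\#\{x\in V\cap\ZZ^N:\ \max|x_i|\le B,\ \ \ell(x)\le\ell\}\ \le\ C\,B^{m-(m-\ell)/D+\epsilon}.
$$
The constants depend only on $K,N,D$ and $\epsilon$.
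\end{theorem}

For $D=2$ the exponents are $(m+1)/2$ and $(m+\ell)/2$, and neither can be lowered for any $m$ and $\ell$. The first is attained by the quadratic Veronese embedding of $\PP^m$. The second is attained by the product of ${\mathbb C}^\ell$ with $m-\ell$ parabolas.

For comparison, the dimension growth theorem \cite{HB,S} saves one power of $B$ over the trivial bound. For smooth hypersurfaces a further bounded saving is known \cite{M,V}, and larger savings are known for systems with many variables and a small singular locus \cite{Bi,M2}. For $D\ge3$, Theorem \ref{main-lines} falls short of the predicted exponent $(m+1)/2$. We prove upper bounds only, and obtain neither asymptotic formulae nor a Hasse principle.

Both theorems come from one general estimate. Let $X\subset\PP^N$ be irreducible of dimension $m\ge1$ over the algebraic closure $\bar K$, and let
$$
1\le\delta_1\le\delta_2\le\cdots\le\delta_m
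$$
be real numbers. Remove from $X$ every irreducible subvariety $Y$, of any dimension $r\ge1$, for which $\deg Y<\delta_r^{\,r}$. Denote what remains by $X^\delta$.

\begin{theorem}\label{main-abstract}
Let $K$ be a global field of any characteristic, let $X$ have degree $d$ and let $\epsilon>0$. There is a constant $C$, depending only on $K,N,d,\epsilon$ and the $\delta_r$, such that
\begin{equation}\label{proj}
\cN(X^\delta;B)\ \le\ C\,B^{\frac2{\delta_1}+\frac1{\delta_2}+\cdots+\frac1{\delta_m}+\epsilon}.
\end{equation}
When $K=\QQ$ we also have
\begin{equation}\label{aff}
\#\{x\in\ZZ^N:\ \max|x_i|\le B,\ (1:x)\in X^\delta\}\ \le\ C\,B^{\frac1{\delta_1}+\cdots+\frac1{\delta_m}+\epsilon}.
\end{equation}
\end{theorem}

The choice $\delta_r=d^{1/m}$ gives the exponents $(m+1)/d^{1/m}$ and $m/d^{1/m}$. These are attained by every Veronese embedding of $\PP^m$. For $m=1$ they are the exponents $2/d$ of Heath-Brown \cite{HB} and $1/d$ of Bombieri and Pila \cite{BP}.

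In higher dimensions the determinant method of \cite{HB,Br} covers the points by $O(B^{(m+1)/d^{1/m}+\epsilon})$ hypersurface sections, and the points on these must still be counted. Repeating the method in each dimension, as in \cite{SW}, gives the exponent $\sum_r(r+1)/\delta_r$. On a surface with its curves of degree less than $e$ removed, Salberger \cite{S} obtained \eqref{aff}, and for rational points the exponent
$$
\max\Bigl(\frac3{\sqrt d},\ \frac2e+\frac3{2\sqrt d}\Bigr)
$$
(see the statements in \cite[Section 2]{V}). Estimate \eqref{proj} replaces $3/(2\sqrt d)$ by $1/\sqrt d$.

We record two more consequences. Suppose that the Seshadri constant of an ample $L$ at $x$ is at least $\delta$. Then $L^r\cdot Y\ge\delta^r$ for every $r$-dimensional $Y$ through $x$ \cite[Proposition 5.1.9]{L}. Hence there are $O(B^{(m+1)/\delta+\epsilon})$ such points with $H_L(x)\le B$. Next let $X$ be a smooth complete intersection of dimension $m\ge2$ and degree $d$ over a number field. By the Lefschetz theorem, its subvarieties of dimension greater than $m/2$ have degree divisible by $d$. So, with no points removed,
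$$
\cN(X;B)\ \le\ C\,B^{\lfloor m/2\rfloor+1+\lceil m/2\rceil d^{-1/m}+\epsilon}.
$$
The term $\lfloor m/2\rfloor+1$ is necessary, because $X$ may contain a linear space of dimension $\lfloor m/2\rfloor$.

In \cite{W} the solutions of a congruence are organised by clusters of roots. We also argue by clusters, although no result of \cite{W} is used. If there are many rational points, then many are congruent modulo a large prime power, and this makes a determinant highly divisible. The argument normally stops when the congruent points fall on a proper subvariety. We keep such subvarieties as clusters, each with its own prime, and put many clusters into a single determinant. The Brunn--Minkowski inequality bounds the divisibility from below by a quantity which is \emph{additive} over clusters. As a result the gains from all dimensions accumulate, while the size of the determinant is paid for only once.

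The $p$-adic determinant estimate is Heath-Brown's \cite{HB}. The use of several primes, and the comparison of auxiliary hypersurfaces along a chain of congruence classes, go back to Salberger \cite{S}. The new ingredients are the additive bound in Lemma \ref{BM} and the merging of clusters in Section \ref{main}.

\section{Notation and preliminaries}\label{prelim}

Subvarieties are closed, irreducible and defined over $\bar K$. We write $R(Y)$ for the homogeneous coordinate ring of a subvariety $Y\subset\PP^N$. For a homogeneous ideal $I\subset R(Y)$, possibly zero or the whole ring, put
$$
n_k(I)=\dim I_k,\qquad \sigma_k(I)=\sum_{0\le i<k}n_i(I).
$$
Since $R(Y)$ is a domain, $n_k(I)$ is nondecreasing in $k$.

A subset of $Y$ is \emph{$k$-dense} if no nonzero element of $R(Y)_k$ vanishes on it. It is then $i$-dense for every $i\le k$. If a form of degree at most $k$ does not vanish on $Y$, then by B\'ezout's theorem its zero set in $Y$ has at most $k\deg Y$ components. Each has dimension $\dim Y-1$ and degree at most $k\deg Y$.

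\subsection{Hilbert functions}

\begin{lemma}\label{growth}
If $Y$ has dimension $r$ and degree at most $e$, and $R=R(Y)$, then
$$
(k-Ne)\,n_k(R)\ \le\ (r+1)\,\sigma_k(R).
$$
\end{lemma}

\begin{proof}
Choose coordinates so that $x_0,\dots,x_r$ have no common zero on $Y$. Each $x_i$ with $i>r$ then satisfies on $Y$ a monic homogeneous equation of degree at most $e$ over $\bar K[x_0,\dots,x_r]$. Consider the standard monomials for the lexicographic order with $x_N>\cdots>x_0$. They form a basis of $R$, every divisor of one is again standard, and each $x_i$ with $i>r$ occurs in them to a power less than $e$. Thus a standard monomial $x^\mu$ of degree $k$ has $\mu_0+\cdots+\mu_r\ge k-Ne$.

For fixed $a\le r$, the map $(\mu,t)\mapsto x^\mu/x_a^t$, defined for $1\le t\le\mu_a$, is an injection into the standard monomials of degree less than $k$. Hence $\sum_\mu\mu_a\le\sigma_k(R)$. Now sum over $a$.
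\end{proof}

Let $\Gamma_r(n)$ be the least possible sum of the degrees of $n$ distinct monomials in $r$ variables. The next proof uses valuations and the Brunn--Minkowski inequality in the manner of Okounkov \cite{O} and of Kaveh and Khovanskii \cite{KK}. It is essential that the constant $A$ needs no upper bound on $\deg Y$.

\begin{lemma}\label{BM}
Let $\delta\ge1$, and let $Y$ have dimension $r\ge1$ and degree at least $\delta^r$. If $A\ge r+\lceil\delta^r\rceil+1$, then for every homogeneous ideal $I\subset R(Y)$ and every $k$,
$$
\Gamma_r(n_k(I))\ \ge\ r\delta\,\bigl(\sigma_k(I)-A\,n_k(I)\bigr).
$$
\end{lemma}

\begin{proof}
Write $R=R(Y)$, $n=n_k(I)$ and $\rho=(r!\,n)^{1/r}$. Put $e=\lceil\delta^r\rceil$ and $a=r+e$.

A general projection maps $Y$ birationally onto a hypersurface of degree $\deg Y\ge e$. So there are linear forms $z_0,\dots,z_r,w$ such that the $z_i$ are algebraically independent in $R$ and $1,w,\dots,w^{e-1}$ are linearly independent over $\bar K[z_0,\dots,z_r]$. (This is also clear when $Y=\PP^N$.) Therefore
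\begin{equation}\label{hilb}
n_j(R)\ \ge\ \sum_{i<e}\binom{j-i+r}{r}\ \ge\ \frac{\delta^r(j-e)^r}{r!}\qquad(j\ge e).
\end{equation}

Take a smooth point of $Y$, and coordinates in which $x_1/x_0,\dots,x_r/x_0$ are local parameters there. For $0\ne f\in R_j$, let $\nu(f)\in\ZZ^r$ be the lexicographically least exponent in the power series of $f/x_0^j$. Then $\nu(fg)=\nu(f)+\nu(g)$. On a subspace of dimension $t$ the function $\nu$ takes exactly $t$ values, and $\nu(R_r)\supset\{0,1\}^r$.

For nonempty finite sets $P,Q\subset\ZZ^r$, the Brunn--Minkowski inequality applied to $P+[0,1]^r$ and $Q+[0,1]^r$ says that
$$
\#\bigl(P+Q+\{0,1\}^r\bigr)^{1/r}\ \ge\ (\#P)^{1/r}+(\#Q)^{1/r}.
$$
Let $i=k-a-t$ with $t\ge1$, and suppose that $I_i\ne0$. Take $P=\nu(I_i)$ and $Q=\nu(R_{e+t})$. Since $I_iR_{e+t}R_r\subset I_k$, inequality \eqref{hilb} gives
$$
(r!\,n_i(I))^{1/r}\ \le\ \rho-\delta t .
$$
For $k-a\le i<k$ we use $n_i(I)\le n$. Altogether
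\begin{equation}\label{sigma}
\sigma_k(I)\ \le\ an+\int_0^{\rho/\delta}\frac{(\rho-\delta t)^r}{r!}\,dt\ =\ an+\frac{\rho n}{(r+1)\delta}.
\end{equation}

Now take the exponents of $n$ monomials attaining $\Gamma_r(n)$, and the union of the unit cubes based at them. This set has volume $n$, and the integral of $u_1+\cdots+u_r$ over it is $\Gamma_r(n)+rn/2$. Among subsets of the positive orthant of volume $n$, this integral is least for the simplex $u_1+\cdots+u_r\le\rho$. Hence
$$
\Gamma_r(n)\ \ge\ \frac{r}{r+1}\,\rho n-\frac{rn}2 .
$$
Together with \eqref{sigma} and $\delta\ge1$ this proves the lemma.
\end{proof}

\subsection{Heights and primes}\label{primes}

A prime $\p$ is a nonarchimedean place of $K$, and $q_\p$ is the size of its residue field. We put $|a|_\p=q_\p^{-{\rm ord}_\p a}$. At a real place we use the usual absolute value, and at a complex place its square. The product formula then holds, and $H(x)=\prod_v\max_i|x_i|_v$.

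For $a\in K$ put $H(a)=H(1:a)$. We need three standard facts. First, $H(x_i/x_j)\le H(x)$. Second, a fixed integer polynomial in elements of height $B^{O(1)}$ has height $B^{O(1)}$. Third, a nonzero element of height $B^{O(1)}$ is a unit at all but $O(\log B)$ primes.

List the primes as $\p_1,\p_2,\dots$ in order of increasing norm. The prime number theorem for $K$ gives $q_{\p_j}=O(j^2)$. For $1\le r\le m$ let
$$
\cP_r=\{\p_j:\ j\equiv r\bmod m\}.
$$
These sets are disjoint. The primes in $\cP_r$ are reserved for subvarieties of dimension $r$.

\subsection{Notation and constants}

In Sections \ref{cong} and \ref{main}, implied constants may depend on $K$, $N$, the $\delta_r$, a parameter $\eta>0$ and the stated bounds for degrees. They never depend on $B$ or on the coefficients of any equation. We write $P\lesssim Q$ for $P\le C(\log B)^CQ$, where $C$ is such a constant. We may assume that $B$ is large, since $\PP^N(K)$ has finitely many points of bounded height.

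\section{Polynomial congruences and determinants}\label{cong}

Let $E\subset\PP^N(K)$ be a finite set. Form the matrix of the values of all monomials of degree $k$ at the points of $E$. We call $E$ \emph{$k$-independent} if this matrix has rank $\#E$. In that case scale each point so that $\max_i|x_i|_\p=1$, and let $d_{\p,k}(E)\ge0$ be the least order at $\p$ of a maximal minor. Put $d_{\p,k}(\emptyset)=0$.

If a $k$-independent set $E$ is the disjoint union of sets $E_a$, then Laplace expansion gives
\begin{equation}\label{super}
d_{\p,k}(E)\ \ge\ \sum_a d_{\p,k}(E_a).
\end{equation}
We measure divisibility by
$$
\Delta_{r,k}(E)\ =\ \sum_{\p\in\cP_1\cup\cdots\cup\cP_r}d_{\p,k}(E)\log q_\p,\qquad \Delta_{0,k}(E)=0 .
$$
Suppose that the points of $E$ have height at most $B$. The product formula, applied to a nonzero maximal minor, gives
\begin{equation}\label{product}
\Delta_{r,k}(E)\ \le\ k\,\#E\,\log B+O_k(1).
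\end{equation}

The lower bounds come from congruences, in the following form.

\begin{proposition}\label{cells}
Let $Y$ have dimension $r$, where $1\le r\le m$, and degree at most $e$. Let $S\subset Y(K)$ be an $e$-dense set of points of height at most $B$. Then $S$ is covered by
\begin{itemize}
\item the zero sets of at most $N+1$ forms of degree at most $e$, none vanishing on $Y$, and
\item $O(\log B)$ subsets $S_\p\subset S$, indexed by primes $\p\in\cP_r$ with $q_\p\lesssim1$.
\end{itemize}
For every $s\ge1$, each $S_\p$ is partitioned into at most $q_\p^{N+r(s-1)}$ \emph{cells of level $s$}, and each partition refines the previous one. Every $k$-independent subset $E$ of a cell of level $s$ satisfies
\begin{equation}\label{local}
d_{\p,k}(E)\ \ge\ s\,\Gamma_r(\#E).
\end{equation}
\end{proposition}

\begin{proof}
Since $\bar K$ is perfect, we may permute the coordinates so that $x_0$ does not vanish on $Y$ and $x_1/x_0,\dots,x_r/x_0$ is a separating transcendence basis of $\bar K(Y)$. For $i>r$ let $P_i(x_0,\dots,x_r,x_i)$ be the irreducible form in these variables which vanishes on $Y$. Its degree is at most $e$, and $P_i'=\partial P_i/\partial x_i$ does not vanish on $Y$.

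As $S$ is $e$-dense, the forms in these variables which have degree $\deg P_i$ and vanish on $S$ are the scalar multiples of $P_i$. By Cramer's rule we may therefore take the coefficients of $P_i$ in $K$ and of height $B^{O(1)}$. The forms in the statement are $x_0$ and the $P_i'$.

Let $x\in S$ be a zero of none of them, scaled so that $x_0=1$. Call $\p$ good for $x$ if the coordinates of $x$ and the coefficients of the $P_i$ are integral at $\p$, and every $P_i'(x)$ is a unit at $\p$. By Section \ref{primes} only $O(\log B)$ primes fail to be good. So one of the first $O(\log B)$ primes of $\cP_r$ is good for $x$. For each of these primes let $S_\p$ be the set of points for which it is good.

Two points of $S_\p$ lie in the same cell of level $s$ if all their coordinates agree modulo $\p$ and their coordinates $x_1,\dots,x_r$ agree modulo $\p^s$. The bound for the number of cells is clear.

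Fix a point $y$ of such a cell. By Hensel's lemma, the coordinates of any point $x$ of the cell are given by fixed power series in $u=(x_1-y_1,\dots,x_r-y_r)$ with $\p$-integral coefficients. The same is then true of every monomial in $x$. Substitute these series into a maximal minor for $E$ and expand by multilinearity. We obtain a convergent sum of integral multiples of determinants, each formed from $\#E$ distinct monomials in $u$. Since $u\equiv0\bmod\p^s$, each of these has order at least $s\Gamma_r(\#E)$.
\end{proof}

\section{The main estimates in Theorem \ref{main-abstract}}\label{main}

One argument proves both estimates. Put $\tau=1$ in the case of \eqref{proj} and $\tau=0$ in the case of \eqref{aff}. Let $S_0$ be the set of points being counted. All sets of rational points below are subsets of $S_0$.

Fix $\eta>0$, put $A=m+\lceil\delta_m^m\rceil+1$, and define
$$
W_k(I)=\sigma_k(I)-A\,n_k(I),\qquad g_r=r+\tau+2\eta .
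$$
We choose integers $e_r,k_r$ by descending induction, starting with $e_m=d$. Given $e_r$ with $r\ge1$, Lemma \ref{growth} lets us choose $k_r>\max(e_r,A)$ so that
\begin{equation}\label{kr}
k_r\,n_{k_r}(R(Y))\ \le\ (r+1+\eta)\,W_{k_r}(R(Y))
\end{equation}
for every $Y$ of dimension $r$ and degree at most $e_r$. Then put $e_{r-1}=e_rk_r$. Finally put $k_0=k_1$. Thus $k_m\le\cdots\le k_1=k_0$.

A subvariety of $X$ of dimension $r$ is \emph{admissible} if its degree is at most $e_r$. If a form of degree at most $k_r$ does not vanish on it, the resulting section has $O(1)$ components, all admissible.

\subsection{Rich subvarieties}

Let $Y$ be admissible of dimension $r$, let $S\subset S_0$ and let $g\ge0$. We say that $Y$ is \emph{$g$-rich for $S$} if the following holds. For every $1\le k\le k_r$ and every homogeneous ideal $I\subset R(Y)$ there is a set $E\subset S\cap Y$ such that

\smallskip
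(R1)\quad $\#E=n_k(I)$, and no nonzero element of $I_k$ vanishes on $E$;

\smallskip
(R2)\quad $\Delta_{r,k}(E)\ \ge\ g\,W_k(I)\log B$.

\smallskip
Condition (R1) says that evaluation maps $I_k$ isomorphically onto $\bar K^E$. In particular $E$ is $k$-independent. Richness persists when $S$ is enlarged. It also persists when $g$ is decreased, since $\Delta_{r,k}\ge0$. A subvariety which is $g$-rich for $S$ contains a point of $S$, and every point of $S$ is $0$-rich for $S$.

\begin{lemma}\label{ceiling}
Let $1\le r\le m$. No admissible subvariety of dimension at most $r$ is $g_r$-rich for $S_0$.
\end{lemma}

\begin{proof}
If $Y$ is a point, then $W_{k_0}(R(Y))=k_0-A>0$ while $\Delta_{0,k_0}=0$. So a point is not $g$-rich for any $g>0$. As $g_r$ increases with $r$, it remains to treat $\dim Y=r\ge1$.

Suppose that $Y$ is $g_r$-rich. Take $k=k_r$ and $I=R=R(Y)$, and let $E$ satisfy (R1) and (R2). We claim that
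\begin{equation}\label{upper}
\Delta_{r,k}(E)\ \le\ (r+\tau+\eta)\,W_k(R)\log B+O(1).
\end{equation}
For $\tau=1$ this follows from \eqref{product} and \eqref{kr}.

Let $\tau=0$. Then $x_0$ does not vanish on $Y$. Choose a basis of $R_k$ which consists of monomials and is adapted to the filtration by the subspaces $x_0^{k-i}R_i$. Evaluate it at the points $(1,x)$ of $E$. By (R1) the determinant is a nonzero integer. It is $O(B^\gamma)$, where
$$
\gamma=\sum_{i=1}^k i\,\bigl(n_i(R)-n_{i-1}(R)\bigr)=k\,n_k(R)-\sigma_k(R)\ \le\ (r+\eta)W_k(R).
$$
The last step uses \eqref{kr} and $\sigma_k\ge W_k$. This proves \eqref{upper}.

By \eqref{kr} we have $W_k(R)\ge1/(r+1+\eta)$. So \eqref{upper} contradicts (R2) once $B$ is large.
\end{proof}

\subsection{Merging clusters}

\begin{lemma}\label{merge}
Let $Y$ be admissible of dimension $r\ge1$. Let $\Omega\subset S_0\cap Y$ be a cell of level $s$ for a prime $\p\in\cP_r$, as in Proposition \ref{cells}. Suppose that the admissible subvarieties $Z\subsetneq Y$ which are $g$-rich for $\Omega$ have a union which is $k_r$-dense in $Y$. Then $Y$ is $g'$-rich for $\Omega$, where
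$$
g'\ =\ g+rs\delta_r\,\frac{\log q_\p}{\log B}.
$$
\end{lemma}

\begin{proof}
Since $R(Y)_{k_r}$ is finite dimensional, finitely many of these subvarieties, say $Z_1,\dots,Z_t$, already have a $k_r$-dense union. Fix $k\le k_r$ and a homogeneous ideal $I\subset R(Y)$.

Let $I^{(a)}$ consist of the elements of $I$ which vanish on $Z_1,\dots,Z_{a-1}$, and let $J^{(a)}$ be the image of $I^{(a)}$ in $R(Z_a)$. Then $J^{(a)}$ is a homogeneous ideal, isomorphic to $I^{(a)}/I^{(a+1)}$. Also $I^{(1)}=I$, and $I^{(t+1)}$ is zero in all degrees up to $k_r$. Therefore
\begin{equation}\label{add}
n_k(I)=\sum_a n_k(J^{(a)}),\qquad W_k(I)=\sum_aW_k(J^{(a)}).
\end{equation}

Since $k\le k_r\le k_{\dim Z_a}$, there is a set $E_a\subset\Omega\cap Z_a$ satisfying (R1) and (R2) for $J^{(a)}$. At each point of $E_a$ some element of $I^{(a)}$ is nonzero. Hence $E_a$ misses $Z_1,\dots,Z_{a-1}$, and the sets $E_a$ are disjoint. Their union $E$ has $n_k(I)$ points. An element of $I^{(a)}_k$ which vanishes on $E_a$ lies in $I^{(a+1)}_k$. So an element of $I_k$ which vanishes on $E$ is zero, and $E$ satisfies (R1).

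By \eqref{super} and \eqref{add},
$$
\Delta_{r-1,k}(E)\ \ge\ \sum_a g\,W_k(J^{(a)})\log B\ =\ g\,W_k(I)\log B .
$$
The prime $\p$ has not been counted here, since it lies in $\cP_r$. The variety $Y$ meets $X^\delta$, so $\deg Y\ge\delta_r^{\,r}$. Thus \eqref{local} and Lemma \ref{BM} give
$$
d_{\p,k}(E)\ \ge\ s\,\Gamma_r(n_k(I))\ \ge\ rs\delta_r\,W_k(I).
$$
Adding the two contributions proves (R2) with $g'$ in place of $g$.
\end{proof}

\subsection{The basic decomposition}

Put $\beta_1=0$ and, for $2\le r\le m$,
$$
\beta_r=\beta_{r-1}+g_{r-1}\Bigl(\frac1{\delta_{r-1}}-\frac1{\delta_r}\Bigr).
$$

\begin{proposition}\label{count}
Let $Y$ be admissible of dimension $r\ge1$, let $S\subset S_0\cap Y$ and let $0<g\le g_m$. Suppose that no admissible subvariety of $Y$, including $Y$ itself, is $g$-rich for $S$. Then
$$
\#S\ \lesssim\ B^{\beta_r+g/\delta_r}.
$$
\end{proposition}

\begin{proof}
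We use induction on $r$, and begin with sets which lie in a section of $Y$.

\smallskip
\emph{Claim.} Let $T\subset S$ fail to be $k_r$-dense in $Y$, and let $0<h\le g$. If no admissible $Z\subsetneq Y$ is $h$-rich for $T$, then $\#T\lesssim B^{\beta_r+h/\delta_r}$.

\smallskip
Indeed, $T$ lies on $O(1)$ admissible subvarieties of dimension $r-1$. If $r=1$ these are points and the claim follows. If $r\ge2$, put $h'=\min(h,g_{r-1})$. By the hypothesis and Lemma \ref{ceiling}, no admissible $Z\subsetneq Y$ is $h'$-rich for $T$. Induction gives $\#T\lesssim B^{\beta_{r-1}+h'/\delta_{r-1}}$. Since $\delta_{r-1}\le\delta_r$,
$$
\beta_{r-1}+\frac{h'}{\delta_{r-1}}\ =\ \beta_{r-1}+h'\Bigl(\frac1{\delta_{r-1}}-\frac1{\delta_r}\Bigr)+\frac{h'}{\delta_r}\ \le\ \beta_r+\frac h{\delta_r}.
$$
This proves the claim.

By the claim with $h=g$, we may assume that $S$ is $k_r$-dense. Apply Proposition \ref{cells} with $e=e_r$. The claim also bounds the points on the $N+1$ sections which appear there. So it suffices to bound a single set $S_\p$.

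Write $q=q_\p$, and regard $S_\p$ as the only cell of level $0$. Put
$$
h_s\ =\ \max\Bigl(0,\ g-rs\delta_r\frac{\log q}{\log B}\Bigr).
$$
Let $s_*$ be the least $s$ with $h_s=0$, so that $1\le s_*=O(\log B)$. For a cell $\Omega$ of level $s\le s_*$, let $U_\Omega$ be the union of all admissible $Z\subsetneq Y$ which are $h_s$-rich for $\Omega$. These sets have three properties.
\begin{enumerate}
\item If $s=0$, then $U_\Omega$ is empty, by hypothesis.
\item If $s\ge1$, then $U_\Omega$ is not $k_r$-dense. Otherwise Lemma \ref{merge} would make $Y$ itself $g$-rich for $S$.
\item If $s=s_*$, then $\Omega\subset U_\Omega$, because points are $0$-rich.
\end{enumerate}

For a cell $\Omega$ of level $s\ge1$, contained in the cell $\Omega'$ of level $s-1$, put
$$
T_\Omega\ =\ (\Omega\cap U_\Omega)\setminus U_{\Omega'} .
$$
By (1) and (3), the sets $T_\Omega$ with $1\le s\le s_*$ cover $S_\p$. By (2), none of them is $k_r$-dense. Moreover no admissible $Z\subsetneq Y$ is $h_{s-1}$-rich for $T_\Omega$. Such a $Z$ would be $h_{s-1}$-rich for $\Omega'$, and so would lie in $U_{\Omega'}$, while containing a point of $T_\Omega$.

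Since $h_{s-1}>0$, the claim gives
$$
\#T_\Omega\ \lesssim\ B^{\beta_r+h_{s-1}/\delta_r}\ =\ q^{-r(s-1)}\,B^{\beta_r+g/\delta_r}.
$$
There are at most $q^{N+r(s-1)}$ cells of level $s$. Hence $\#S_\p\lesssim s_*q^NB^{\beta_r+g/\delta_r}$, and $s_*q^N\lesssim1$.
\end{proof}

\subsection{Putting the estimates together}

By Lemma \ref{ceiling}, Proposition \ref{count} applies with $Y=X$, $S=S_0$ and $g=g_m$. Summation by parts shows that the resulting exponent is
$$
\beta_m+\frac{g_m}{\delta_m}\ =\ \frac{g_1}{\delta_1}+\sum_{r=2}^m\frac{g_r-g_{r-1}}{\delta_r}\ =\ \frac{1+\tau+2\eta}{\delta_1}+\sum_{r=2}^m\frac1{\delta_r}.
$$
Take $\eta=\epsilon/3$ and absorb the power of $\log B$. This proves Theorem \ref{main-abstract}.

\section{The cases of ample line bundles and of equations of bounded degree}

\subsection{Proof of Theorem \ref{main-ample}}

Embed $X$ in $\PP^N$ by $L^{\otimes a}$. For a subvariety $Y$ of dimension $r$, the intersection number $L^r\cdot Y$ is a positive integer. Hence $\deg Y=a^r\,L^r\cdot Y\ge a^r$. Apply \eqref{proj} with every $\delta_r=a$ to each component of $X$ over $\bar K$ of positive dimension. Nothing is removed, and so
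$$
\cN(X,L;B)=\cN(X;B^a)\ \le\ C\,(B^a)^{(m+1)/a+\epsilon/a}.
$$

\subsection{Subvarieties through a point on no line}

The next lemma is the bound for Seshadri constants of Ito and Miura \cite{IM}, in the form we need. We include a proof, by Pukhlikov's method of hypertangent divisors, which is valid in every characteristic.

\begin{lemma}\label{lines}
Let $V\subset\bar K^N$ be the zero set of polynomials of degree at most $D$, and let $x\in V$ lie on no line in $V$. Let $Y\subset\PP^N$ be a subvariety of dimension $r$ through $x$ whose affine part lies in $V$. Then
$$
\deg Y\ \ge\ \Bigl(\frac D{D-1}\Bigr)^r\,{\rm mult}_xY .
$$
\end{lemma}

\begin{proof}
This is clear for $r=0$, so let $r\ge1$ and take $x=0$. For each defining polynomial $f$, let $f_{\le j}$ be the sum of its terms of degree at most $j$. Suppose that all the $f_{\le j}$ with $1\le j<D$ vanish on the affine part of $Y$. Then every homogeneous part of every $f$ vanishes at some point $y\ne0$. The line through $0$ and $y$ then lies in $V$, which is excluded.

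So some $f_{\le j}$ with $1\le j<D$ does not vanish on $Y$. Homogenised to degree $j$, it cuts out on $Y$ an effective cycle $\sum a_ZZ$ of degree $j\deg Y$. Near $x$ the same cycle is cut out by $f_{\le j}-f$, which vanishes to order at least $j+1$. The multiplicity of a proper intersection is at least the product of the multiplicities \cite[Section 12.4]{F}, so
$$
\sum a_Z\,{\rm mult}_xZ\ \ge\ (j+1)\,{\rm mult}_xY .
$$
Apply the inductive hypothesis to those $Z$ which contain $x$. This gives
$$
j\deg Y\ \ge\ \Bigl(\frac D{D-1}\Bigr)^{r-1}(j+1)\,{\rm mult}_xY,
$$
and $(j+1)/j\ge D/(D-1)$.
\end{proof}

\subsection{Proof of Theorem \ref{main-lines}}

By B\'ezout's inequality, a set defined by equations of degree at most $D$ has at most $D^N$ components, each of degree at most $D^N$. Apply Theorem \ref{main-abstract} with every $\delta_r=D/(D-1)$ to each component of positive dimension, or to its projective closure. By Lemma \ref{lines}, a point which lies on no line is not removed. This proves (i), and also the case $\ell=0$ of (ii).

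For the general case of (ii), let $x$ be one of the points being counted and put $C_x=\{h:\ x+{\mathbb C}h\subset V\}$. This cone is also defined by equations of degree at most $D$. We choose integral linear forms $\lambda_1,\dots,\lambda_\ell$ in turn. We require $\lambda_{i+1}$ to be nonconstant on every positive dimensional component of
$$
C_x\cap\{\lambda_1=\cdots=\lambda_i=0\}\qquad\text{and of}\qquad V\cap\{y:\ \lambda_j(y)=\lambda_j(x)\text{ for }j\le i\}.
$$
There are at most $2D^N$ such components, and each excludes a proper linear subspace of forms. So the coefficients of the $\lambda_i$ can be taken to be $O(1)$.

The slice $V\cap\{y:\lambda_j(y)=\lambda_j(x),\ j\le\ell\}$ has dimension at most $m-\ell$ and is defined by equations of degree at most $D$. It contains no line through $x$. As $x$ varies, only $O(B^\ell)$ slices occur. The case $\ell=0$ is uniform in the coefficients, so it applies to all of them. The total count is therefore
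$$
O\bigl(B^{\ell+(m-\ell)(1-1/D)+\epsilon}\bigr)\ =\ O\bigl(B^{m-(m-\ell)/D+\epsilon}\bigr).
$$

\end{document}
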